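\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\numberwithin{equation}{section}

\newcommand{\MS}{\mathcal{MS}ph}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{A Witten--Kontsevich theorem for spherical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic volumes of the moduli spaces of spherical surfaces with conical points, in all genera and with no bound on the angles, are generated by a single matrix integral: the generalised Kontsevich model whose potential has derivative $\cosh(2\pi\sqrt y)/2\pi$. As corollaries, the volumes obey topological recursion, and their partition function has the determinantal form of a KP tau function. The proof uses Delaunay triangulations. Its main point is that moving the corners of a bordered surface, at fixed holonomy, acts as a gauge transformation on a Lax operator whose variable is the radius of an empty disc.
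\end{abstract}

\maketitle

\section{Introduction and results}

Let $\MS_{g,n}(\theta)$ be the moduli space of oriented surfaces of genus $g$ with a metric of curvature $+1$ and $n$ labelled conical points of angles $\theta_1,\dots,\theta_n>0$, measured in radians. We always assume $n\ge1$ and $2g-2+n>0$. The holonomy of such a metric lies in $\SO(3)$. Pulling back the Goldman measure \cite{Gol84} gives an orbifold volume $V_{g,n}(\theta)$, normalised in Section~\ref{sec:background}.

\medskip

Several basic invariants of the moduli space of curves are governed by matrix integrals and by topological recursion \cite{EO07}. The first examples were the Euler characteristic \cite{HZ86} and the intersection numbers of $\psi$-classes \cite{Kon92}. Giacchetto, Lewa\'nski and Norbury \cite{GLN23} showed that the Euler characteristic runs parallel to the Masur--Veech volumes, which measure flat surfaces, and pointed out that both obey topological recursion. In negative curvature the corresponding statement is the following.

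\begin{thm}[\cite{Mir07,EO07b}]\label{thm:Mir}
Up to normalisation, the Laplace transforms of the Weil--Petersson volumes of moduli spaces of bordered hyperbolic surfaces obey topological recursion on the curve $x=z^2$, $y=\sin(2\pi z)$.
\end{thm}

Volumes have since been computed for hyperbolic cone surfaces \cite{DN09,AMN23,WP26} and for flat cone surfaces \cite{Sau20}. Positive curvature is of a different nature. A conformal class can contain no spherical metric or many, area can bubble off, and $\MS_{g,n}(\theta)$ can have many components \cite{MP19}. Even the topology of $\MS_{1,1}(\theta)$ was determined only recently \cite{EMP23}. We are not aware of a matrix model or a recursion for these spaces in the literature.

\medskip

Our main result provides both. Put
\begin{equation}\label{eq:F}
F_{g,n}(z_1,\dots,z_n)=(-1)^{3g-3+n}\int_{\mathbb R_{>0}^n}V_{g,n}(\theta)\prod_{i=1}^n\sgn\bigl(\sin\tfrac{\theta_i}{2}\bigr)e^{-z_i\theta_i}\,d\theta_i,
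\end{equation}
and introduce the curve
\begin{equation}\label{eq:curve}
y=z^2,\qquad x=X(y)=\frac{\cosh(2\pi z)}{2\pi}.
\end{equation}
Let $U$ be a primitive of the entire function $X$. For $z_1,\dots,z_N>0$ consider the integral over Hermitian $N\times N$ matrices
\begin{equation}\label{eq:GKM}
\int dY\exp\Bigl(\frac1h\Tr\bigl(\mathrm{diag}(x_1,\dots,x_N)\,Y-U(Y)\bigr)\Bigr).
\end{equation}
Let $\mathcal Z_N=1+O(h)$ be its formal expansion at $Y=\mathrm{diag}(y_1,\dots,y_N)$, divided by the Gaussian approximation.

\begin{thm}\label{thm:main}
The integrals \eqref{eq:F} converge absolutely for $z_i>0$, and for every $N$
\begin{equation}\label{eq:main}
\log\mathcal Z_N=\sum_{g,n}\frac{h^{2g-2+n}}{n!}\sum_{k_1,\dots,k_n=1}^N F_{g,n}(z_{k_1},\dots,z_{k_n}).
\end{equation}
\end{thm}

The theorem determines $V_{g,n}(\theta)$ for almost every $\theta$. We make no claim about exceptional angles, such as multiples of $2\pi$. There are two consequences. The first is the counterpart of Theorem~\ref{thm:Mir}.

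\begin{cor}[Topological recursion]\label{cor:TR}
The forms $\omega_{g,n}=d_1\cdots d_nF_{g,n}$ are meromorphic in $y_1,\dots,y_n\in\mathbb C$, with poles only at $y_i=-m^2/4$, $m\ge1$. Put $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=dy_1dy_2/(y_1-y_2)^2$, and let $y\mapsto\bar y$ be the local involution $z\mapsto im-z$ at $z=im/2$. With $I=\{2,\dots,n\}$,
\begin{equation*}
\omega_{g,n}(y_1,y_I)=\sum_{m=1}^\infty\Res_{y=-m^2/4}\frac{\frac12\int_{\bar y}^{y}\omega_{0,2}(y_1,\cdot)}{\omega_{0,1}(y)-\omega_{0,1}(\bar y)}
\Bigl(\omega_{g-1,n+1}(y,\bar y,y_I)+\sum\omega_{g_1,|J|+1}(y,y_J)\,\omega_{g_2,|K|+1}(\bar y,y_K)\Bigr),
\end{equation*}
where the inner sum is over $g_1+g_2=g$ and $J\sqcup K=I$, without the terms containing $\omega_{0,1}$.
\end{cor}

\begin{cor}[Integrability]\label{cor:KP}
The exponential of the right-hand side of \eqref{eq:main} has the form of a KP tau function in Miwa variables. It equals $\det(\varphi_j(y_k))/\det(y_k^{j-1})$, where $\varphi_j$ is the formal expansion at $v=y$ of
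\begin{equation*}
\varphi_j(y)=\sqrt{\frac{X'(y)}{2\pi h}}\int v^{j-1}\exp\Bigl(-\frac{U(v)-U(y)-X(y)(v-y)}{h}\Bigr)dv.
\end{equation*}
\end{cor}

For example, $F_{0,3}$ is the second divided difference of $1/X'$, and $F_{1,1}=-(\log X')''/(24X')$. Inverting the latter gives
\begin{equation*}
V_{1,1}(\theta)=\frac{|\vartheta|\,(\theta^2-\vartheta^2)}{192\pi},\qquad \vartheta\equiv\theta \bmod 4\pi,\quad|\vartheta|\le2\pi .
\end{equation*}
This vanishes for $\theta<2\pi$, as Gauss--Bonnet requires.

\subsection{A parallel with Weil--Petersson volumes}

Write $z=im/2+\zeta$. The part of $y\,dx$ that enters the $m$-th residue is $\pm im\,\zeta\sinh(2\pi\zeta)\,d\zeta$. The spherical recursion therefore couples infinitely many copies of Mirzakhani's recursion at imaginary lengths, one for each dimension $m$ of an irreducible representation of $\mathrm{SU}(2)$. A structure of this kind was found by Collier, Eberhardt, M\"uhlmann and Rodriguez for the complex Liouville string \cite{CEMR24}. The curve \eqref{eq:curve} is a degeneration of theirs, and their formula suggested our statement. It plays no role in the proof.

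\medskip

The proof borrows several ideas. The Voronoi graph of a spherical surface was studied in \cite{MP19,EMP23}, and our bending angles are Thurston's coordinates for projective structures \cite{KP94}. We found the Lax operator by recognising the equation for removing a triangle as a dressing chain \cite{VS93}; see \cite{MS10} for Lax forms of related coagulation equations. The generalised Kontsevich model is due to \cite{Kon92,KMMMZ92}. For polynomial potentials, its Tutte equation and its topological recursion are proved in \cite{BCEG21}; see also \cite{GJYZ26}.

\subsection*{Outline of the paper}

Section~\ref{sec:background} writes the volumes as sums over triangulations and extends these sums to bordered surfaces. Section~\ref{sec:proofs} deduces the results above from one constraint, Proposition~\ref{prop:constraint}. Section~\ref{sec:symmetries} proves this constraint. The appendix contains the estimates and the computation of one limit.

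\section{Background on Delaunay triangulations}\label{sec:background}

An \emph{arc} $\xi=(r,\phi)\in(0,\pi)^2$ is a piece of the boundary of a disc of radius $r$ in $\mathbb S^2$, run counterclockwise through the central angle $2\phi$. If its ends are at distance $\ell$, put
\begin{equation*}
b=\sin\tfrac\ell2=\sin r\sin\phi,\qquad \cos\phi+i\sin\phi\cos r=\sqrt{1-b^2}\,e^{i\gamma}.
\end{equation*}
Then $\gamma$ is the angle between the arc and its chord, and $d\xi=dr\,d\phi=db\,d\gamma/\sin\phi$. The vector field
\begin{equation*}
\partial_\gamma=\cos r\,\partial_\phi-\sin r\cot\phi\,\partial_r
\end{equation*}
\emph{bulges} the arc outwards while fixing its ends. For $0<\beta\le2\pi$ we put
\begin{equation}\label{eq:G}
G_\sigma(\beta)=\sum_{k\ge0}e^{-\sigma(\beta+2\pi k)},\qquad\text{so that}\qquad G_\sigma(\pi-\phi)=\frac{e^{\sigma\phi}}{2\sinh\pi\sigma},
\end{equation}
and we extend $G_\sigma$ periodically.

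\subsection{Configurations and bendings}

Let $T$ be a triangulation of a compact oriented surface, self-gluings allowed, with edges $T_1$ and triangles $T_2$. Interior vertices are called \emph{punctures}, boundary vertices \emph{corners}, and boundary edges \emph{sides}. A \emph{configuration} consists of an $\SO(3)$ local system of spheres on the complement of the punctures, a fixed point of the holonomy at each puncture, and an arbitrary point at each corner.

The fundamental group is free, so the local systems carry a Haar probability measure. Give each corner the uniform probability measure. Give each of the two fixed points at a puncture the mass $(2\sin\frac\theta2)^{-2}$, where $\theta$ is the rotation angle. This defines a measure $\mu$ which depends only on the marked surface. With delta functions taken relative to probability measures,
\begin{equation*}
\int_{\SO(3)}\delta(RA,A')\,\delta(RB,B')\,dR=\frac{\delta(b-b')}{2b},
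\end{equation*}
while $\delta(RA,A)\,dA$ has mass $(2\sin\frac\theta2)^{-2}$ at each fixed point of $R$. Hence $\mu$ is also obtained by taking three uniform points for each triangle and a factor $\delta(b-b')/2b$ for each interior edge.

Each triangle of a configuration has a circumdisc, on whose boundary its vertices lie in counterclockwise order. Across an interior edge $e$, bulging takes one circumdisc to the other in a time $\beta_e\in\mathbb R/2\pi\mathbb Z$. A \emph{bending} is a choice of positive real lifts of all the $\beta_e$. The \emph{angle} $\theta_v$ at a vertex is the sum of the $\beta_e$ over the ends of edges at $v$.

\begin{lem}\label{lem:Delaunay}
Spherical surfaces with trivalent Voronoi graph correspond bijectively to isomorphism classes of triples: a triangulation of a closed surface, a configuration with no edge of length zero, and a bending. The configuration is the holonomy and the cone angles are the $\theta_v$.
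\end{lem}

\begin{proof}
The distance to the set of cone points is less than $\pi$. Otherwise the exponential map would extend to a covering by $\mathbb S^2$ with at most one ramification point, forcing $g=0$ and $n\le1$. So each point of the Voronoi graph is the centre of an immersed empty disc. Along an edge of the graph this disc bulges through two fixed cone points, and at a vertex it meets three. This gives the triple.

Conversely, as a disc bulges for the time $\beta_e$, its centre moves monotonically along the bisector of $e$. The radii to the ends of $e$ sweep out two immersed spherical triangles, each with angle $\beta_e$ at an end of $e$. Glue these pieces along the radii of the circumdiscs. The angles at each circumcentre add up to $2\pi$. The radial coordinate is $1$-Lipschitz and is the length of a path to a cone point, so it is the distance to the cone points. Hence the two constructions are inverse.
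\end{proof}

A non-trivalent Voronoi graph requires four concyclic points, which is a null condition on the holonomy.

We normalise the Goldman form as $\sum d\alpha\wedge d\,\mathrm{tw}$, where $\alpha\in(0,\pi)$ are the rotation angles along a pants decomposition and $\mathrm{tw}\in\mathbb R/2\pi\mathbb Z$ are the twists. Its Liouville measure $\mathrm{vol}_\theta$ disintegrates the Haar measure \cite{Wit91,AMW02}:
\begin{equation}\label{eq:Goldman}
\mathrm{vol}_\theta\otimes d\theta=(8\pi^2)^{2g-2+n}\mu^\flat,\qquad\mu^\flat=\prod_{\text{punctures}}\bigl|2\sin\tfrac{\theta_v}2\bigr|\,\mu .
\end{equation}
To check the constant, note that the Haar measure for a pair of pants is $(8\pi^2)^{-1}\prod2\sin\frac{\alpha_i}2\,d\alpha_i$, and that each gluing contributes $\delta(\alpha-\alpha')\,d\,\mathrm{tw}/(2\sin\frac\alpha2)^2$.

The measure $\mu^\flat$ is finite. Indeed, $1/|\sin\frac\alpha2|$ lies in $L^p(\SO(3))$ for $p<3$, and a commutator of Haar elements has density $\pi/|4\sin\frac\alpha2|$. All peripheral holonomies but one are independent Haar elements, and the last is a Haar element or a product of commutators. So Cauchy--Schwarz applies.

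Put $\hbar=4ih$. Lemma~\ref{lem:Delaunay} and \eqref{eq:Goldman} show that \eqref{eq:F} converges and that
\begin{equation}\label{eq:closed}
h^{2g-2+n}F_{g,n}=\sum_T\frac{(2\hbar)^{|T_1|}(\pi/2\hbar)^{|T_2|}}{|\Aut T|}\int d\mu\sum_{\text{bendings}}\ \prod_{v=1}^n2i\sin\tfrac{\theta_v}2\,e^{-z_v\theta_v}.
\end{equation}

\subsection{Correlators}

Consider the superspace with basis $k^-,k^+$ for $1\le k\le N$, and supertrace $\Str=\Tr_--\Tr_+$. Let $Z$ be diagonal with eigenvalues $Z_{k^\pm}=z_k\pm i/2$. We call $z_k$ the \emph{label} of $k^\pm$, and write $z$ also for the diagonal matrix of labels. The weight of a puncture in \eqref{eq:closed}, summed over labels, is $\Str e^{-\theta Z}$.

Now let every component of $T$ have boundary. We also allow \emph{digons}, consisting of a single edge which counts as two sides. Equip the $j$-th side with an arc $\xi_j$ through its ends, whose disc plays the role of the circumdisc of a missing triangle. Then sides and digons also have bendings, and these count in the angles of the corners. We define the correlators of a symbolic supermatrix field $\Phi$ by
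\begin{equation}\label{eq:correlator}
\begin{split}
\Bigl\langle\int\psi(\xi)\prod_j\Str\bigl(A_j\Phi(\xi_j)\bigr)d\xi_j\Bigr\rangle
=\sum_T&(2\hbar)^{|T_1|}\Bigl(\frac\pi{2\hbar}\Bigr)^{|T_2|}\int d\mu\prod_j\frac{d\gamma_j}{2\sin\phi_j}\,\psi(\xi)\\
&\times\sum_{\text{bendings}}\ \prod_{\text{punctures}}\Str e^{-\theta_vZ}\prod_{\substack{\text{boundary}\\\text{circles}}}\Str\bigl(\cdots A_{j'}e^{-\theta_vZ}A_j\cdots\bigr).
\end{split}
\end{equation}
Here side $j$ ends and side $j'$ starts at the corner $v$. The $A_j$ are even; odd matrices are first multiplied by Grassmann parameters. Each order in $\hbar$ involves finitely many $T$.

We write $*$ for the matrix product combined with convolution in $\phi$. A side lies on a triangle or on a digon. In the first case let $\xi_\beta$ be the bulged arc through the third vertex, which cuts it as $\phi=\phi_1+\phi_2$. The area element for that vertex is $4b_1b_2\,d\beta\,d\phi_1/\sin\phi$, so removing the triangle replaces $\Phi(\xi)$ by
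\begin{equation}\label{eq:triangle}
\int_0^\infty e^{-\beta Z}\bigl(\sin r\;\Phi*\Phi\bigr)(\xi_\beta)\,e^{-\beta Z}d\beta .
\end{equation}
In the second case $\Phi_{pq}(\xi)$ is contracted with a \emph{partner} $\Phi_{qp}(\xi')$, with weight
\begin{equation}\label{eq:digon}
\hbar\,\delta(\log b-\log b')\,G_{Z_p+Z_q}(\pi-\gamma-\gamma').
\end{equation}

When fields are multiplied as matrices, their indices are joined into lines, and each closed line carries a supertrace. Every correlator is therefore a series of the form
\begin{equation}\label{eq:series}
\mathcal G=\sum_n\frac1{n!}\sum_{k_1,\dots,k_n}\mathcal G_n(z_{k_1},\dots,z_{k_n})
\end{equation}
with $\mathcal G_n$ symmetric, depending possibly on the label of an open line. By polynomiality in the multiplicities of the labels, an identity of such series for all $N$ is the same as an identity of their coefficients $\mathcal G_n$. We always argue on coefficients, so \emph{different lines may be given different labels}.

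\section{Proofs}\label{sec:proofs}

Let $\mathcal F$ be the right-hand side of \eqref{eq:main}, formed for the moment from any symmetric analytic functions $F_{g,n}$. For a series \eqref{eq:series}, let $\partial\mathcal G$ be the series with coefficients $\partial_z\mathcal G_{n+1}(z,\dots)$. Put
\begin{equation*}
\nabla=\partial+(\partial\mathcal F)+\sum_k\Bigl(\frac1{z-z_k}+\frac1{z+z_k}\Bigr),\qquad x'=\frac{dx}{dz}=\sinh2\pi z .
\end{equation*}
Define a series $H(u;z)$, order by order in $h$, by the \emph{Tutte equation}
\begin{equation}\label{eq:Tutte}
(u-y)H(u;z)=1+h\Bigl(\frac{\nabla H(u;z)}{x'}-\sum_k\frac{H(u;z_k)}{x-x_k}\Bigr).
\end{equation}
Here $\partial$ acts only on the summed labels. The poles at $z=z_k$ cancel, and the coefficients of $H$ are rational in $u$. Below, $\Res_u$ is the sum of all finite residues.

\begin{prop}\label{prop:constraint}
For the functions \eqref{eq:F} we have
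\begin{equation}\label{eq:constraint}
\sum_k\Res_uX(u)H(u;z_k)\,du=\sum_kx_k .
\end{equation}
\end{prop}

We prove this in Section~\ref{sec:symmetries}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Convergence was shown in Section~\ref{sec:background}. By Wick's theorem, $\log\mathcal Z_N$ has the form \eqref{eq:main} with coefficients $F^{\mathrm K}_{g,n}$. These are sums over ribbon graphs with vertices of valence at least three. In terms of divided differences, an edge has weight $1/X[y_i,y_j]$ and a vertex has weight $-X[y_{i_1},\dots,y_{i_d}]$.

\medskip

\textbf{Claim 1.} The functions $F^{\mathrm K}_{g,n}$ satisfy \eqref{eq:constraint}. Let $H_k$ be the expectation of $((u-Y)^{-1})_{kk}$ in \eqref{eq:GKM}. Multiplication by $Y$ is $h$ times differentiation in the external matrix, and the expected resolvent is an equivariant function of that matrix. Hence
\begin{equation*}
uH_1-1=\mathbb E[Y_{11}]H_1+h\,\partial_{x_1}H_1+h\sum_{k\ne1}\frac{H_1-H_k}{x_1-x_k}.
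\end{equation*}
Restoring the Gaussian factor gives
\begin{equation*}
\mathbb E[Y_{11}]=y_1+h\,\partial_{x_1}\Bigl(\log\mathcal Z_N+\frac12\sum_{j,k}\log\frac{y_j-y_k}{x_j-x_k}\Bigr).
\end{equation*}
Together these are \eqref{eq:Tutte}, with the term $k=1$ read as a limit. Integration by parts gives $\mathbb E[\Tr X(Y)]=\sum x_k$, which is \eqref{eq:constraint}.

\medskip

\textbf{Claim 2.} $F_{g,n}=F^{\mathrm K}_{g,n}$. Take the coefficient of $h^{2g-1+n}$ with $n$ labels in \eqref{eq:constraint}. The term $h\,\partial\mathcal F/(x'(u-y)^2)$ of $H$ contributes $\sum_i\partial_{y_i}F_{g,n}$. All other terms involve smaller values of $2g-2+n$. By induction, $F_{g,n}-F^{\mathrm K}_{g,n}$ is invariant under $y_i\mapsto y_i+t$ for all $i$ at once.

As $t\to+\infty$, $F_{g,n}$ tends to zero by dominated convergence. Each divided difference of $X$ equals $e^{2\pi\sqrt t}$ up to powers of $t$, and each graph has more edges than vertices. So $F^{\mathrm K}_{g,n}$ tends to zero as well, and the difference vanishes.
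\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:TR}]
Choose polynomials $X_p\to X$ locally uniformly, with simple critical points. By the main theorem of \cite{BCEG21}, with no unmarked faces, the forms $d_1\cdots d_nF^{\mathrm K}_{g,n}$ for $X_p$ are given by topological recursion on $x=X_p(y)$, with our $\omega_{0,1}$ and $\omega_{0,2}$. In particular their poles lie at the zeros of $X_p'$.

The graph sums converge wherever the edge weights are finite. By Cauchy's formula they then converge locally uniformly away from the zeros $-m^2/4$ of $X'$, which are simple. Passing to the limit on a small circle shows that the $m$-th residue in the statement is the principal part of $\omega_{g,n}$ at $y_1=-m^2/4$.

It remains to exclude a contribution from infinity. Summing over bendings in \eqref{eq:closed} gives a factor $G_{z_i+z_j}(\beta_e)$ for each edge. For $z_2,\dots,z_n>0$, these factors are uniformly bounded on the half circles $|z_1|=m/2+1/4$, $\operatorname{Re}z_1\ge0$. Thus $F_{g,n}$ is uniformly bounded on a sequence of expanding circles in the $y_1$-plane. By Cauchy's formula, its derivative is the sum of its principal parts.
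\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KP}]
The Harish-Chandra--Itzykson--Zuber formula reduces \eqref{eq:GKM} to this determinant for any potential \cite{Kon92,KMMMZ92}.
\end{proof}

\section{Symmetries of the correlators}\label{sec:symmetries}

We work in the convolution algebra of distributions in $\phi\in(-\infty,\pi)$ supported in $[0,\pi)$, and omit the sign $*$. Thus \emph{a product of fields only involves arcs with $\sum\phi_j<\pi$}. Let $s=\frac12\partial_\phi$, and let $D$ be pointwise multiplication by $-2\phi$. Then $D$ is a derivation and $Ds=1$. Put
\begin{equation*}
a^\pm=e^{\pm2z\phi}=\frac1{2(s\mp z)},\qquad C=\cot\phi\cdot\Phi\ \text{ (pointwise)},\qquad\Phi^\pm=C\pm i\Phi,\qquad\tau=\tan\frac r2 .
\end{equation*}
Let $E\colon k^-\mapsto k^+$ and $\bar E\colon k^+\mapsto k^-$ be the odd shift matrices. They satisfy $[Z,E]=iE$, $[Z,\bar E]=-i\bar E$ and $\{E,\bar E\}=1$. Define
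\begin{equation}\label{eq:Lax}
f=\Phi-\frac Z{\sin r},\qquad\Lambda=-2i\tau(s+z)E+E\Phi^+-\Phi^-E .
\end{equation}

\begin{thm}\label{thm:gauge}
Let $Q$ be the odd derivation given by the gauge transformation
\begin{equation*}
Q\Phi=\partial_r\Lambda-i[f,\Lambda].
\end{equation*}
Let $O$ be an iterated integral in $r$, over a compact interval of $(0,\pi)$ and with smooth kernel, of a product of fields $\Phi$ and $D\Phi$. Then $\langle QO\rangle=0$.
\end{thm}

\begin{proof}
We move one corner and count the bendings that appear or disappear.

\subsubsection*{Three moves}
An arc can be bulged. Its initial point can be slid backwards along its circle, or pushed along the outward normal, at unit speed and with the final point fixed. The table gives the outward speed $\nu$ of the circle at the point $\phi=\phi_1+\phi_2$. It also gives the rates of change of the arc and of the angles at its two corners, the latter relative to parallel transport.
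\begin{equation*}
\begin{array}{c|ccccc}
&\nu&\dot r&\dot\phi&\dot\theta_{\rm initial}&\dot\theta_{\rm final}\\ \hline
\text{bulge}&\frac{2\sin r\sin\phi_1\sin\phi_2}{\sin\phi}&-\sin r\cot\phi&\cos r&-1&-1\\[1ex]
\text{slide}&0&0&\frac1{2\sin r}&-\cot r&0\\[1ex]
\text{push}&\frac{\cos\phi_1\sin\phi_2}{\sin\phi}&\frac12&0&\frac{\cot\phi}{2\sin r}&-\frac{\cot\phi}{2\sin r}
\end{array}
\end{equation*}
For the last row, write $\nu=\frac12+\frac{\sin(\phi_2-\phi_1)}{2\sin\phi}$. This is a change of radius plus a sideways motion of the centre, and the angles change by the slopes of $\nu$ at the ends. To each move attach the expression
\begin{equation}\label{eq:move}
b(\dot r\partial_r+\dot\phi\partial_\phi)\frac\Phi b+\dot\theta_{\rm initial}Z\Phi+\dot\theta_{\rm final}\Phi Z+\frac12\int_0^\phi\frac{\nu\sin\phi}{\sin\phi_1\sin\phi_2}\Phi(r,\phi_1)\Phi(r,\phi_2)\,d\phi_1 .
\end{equation}
The results $\mathsf B$, $\mathsf S$, $\mathsf P$ are
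\begin{align*}
\mathsf B/\sin r&=-\partial_rC+\Phi^2+(2s\cos r\,\Phi-Z\Phi-\Phi Z)/\sin r,\\
2\mathsf S&=(2s\Phi-C)/\sin r-2\cot r\,Z\Phi,\\
2\mathsf P&=\partial_r\Phi-\cot r\,\Phi+[Z,C]/\sin r+C\Phi .
\end{align*}
Reversing all products gives the expressions $\tilde{\mathsf S}$ and $\tilde{\mathsf P}$ for sliding the final point forwards and pushing it outwards.

\subsubsection*{The balance of bendings}
Fix a marked surface. Sum the measure in \eqref{eq:correlator} over triangulations and bendings, with the weights of the punctures, and push it forward to the boundary data $(\xi_j,\theta_v)$. The correlator is the Laplace transform in the corner angles of $\mathcal A\prod b_j$, where $\mathcal A$ is, up to a constant, the density of the push-forward of $\mu\prod d\gamma_j$ with respect to $\prod2b_jdb_jd\gamma_j\prod d\theta_v$.

Move one corner and its adjacent arcs, fixing the local system and all other points. This preserves the measure on the fibres over the boundary data. To see it, choose a unit tangent vector at each corner. The moves are then combinations, with coefficients depending only on the boundary data, of bulgings and of translations of these frames in $\SO(3)$. Each of these preserves both the measure upstairs and the reference measure downstairs.

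The derivative of $\mathcal A$ along the move is therefore the net flux through the walls on which a lift $\beta_e$ equals $0$. For test functions supported where all $b_j$ are bounded below, this is the divergence theorem at fixed local system. The integrand is bounded, the walls are semialgebraic, and interior edges of length zero occur in codimension two. Lemma~\ref{lem:bounds} removes the restriction on the support. There are three kinds of wall.
\begin{enumerate}
\item The edge $e$ is interior. If it is the inner edge of a self-folded triangle, then $\beta_e$ is the angle of a puncture and does not move. Otherwise its two triangles have the same circumdisc. The flipped edge has bending $-\beta_e$, and $\mu$ and all angles are unchanged by the flip. The two fluxes cancel.
\item The edge $e$ is a digon. Then its two arcs are complementary, which is excluded by $\sum\phi_j<\pi$.
\item The edge $e$ is a side of a triangle whose third vertex lies on its arc. Bendings are lost at a rate proportional to the outward speed of the circle relative to that vertex. Comparing with \eqref{eq:triangle}, the loss is the integral in \eqref{eq:move}, with $\nu$ the relative speed.
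\end{enumerate}

\subsubsection*{A complex move}
Let $\mathbf t$ and $\mathbf n$ be the unit tangent and outward normal of the arc starting at a corner $v$. Give $v$ the complex velocity $2(i\mathbf n-\mathbf t)$. This vector has eigenvalue $e^{-i\theta}$ under counterclockwise rotation by $\theta$. In the frame of the arc ending at $v$, it therefore has the same components multiplied by $e^{-i\theta_v}$. Move the two arcs by $\mathsf L$ and $e^{-i\theta_v}\mathsf R$, where
\begin{align*}
\mathsf L&=2i\mathsf P+2\mathsf S-\frac{\mathsf B}{\sin r}=\partial_r\Phi^++i\Phi^+\Phi+\frac{i[Z,\Phi^+]-\Phi^+}{\sin r}+\tau(2s+2Z+i)\Phi,\\
\mathsf R&=2i\tilde{\mathsf P}-2\tilde{\mathsf S}+\frac{\mathsf B}{\sin r}=-\partial_r\Phi^-+i\Phi\Phi^--\frac{i[Z,\Phi^-]-\Phi^-}{\sin r}-\tau\Phi(2s+2Z-i).
\end{align*}
Weight the corner by $Ee^{-\theta_vZ}$. Since $e^{-i\theta}Ee^{-\theta Z}=e^{-\theta Z}E$, the two moves replace the fields of the two sides by $E\mathsf L$ and $\mathsf RE$.

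The corner $v$ can also be the third vertex in a wall of the third kind. Its outward speed is then $2ie^{-i\theta'}$, where $\theta'$ is the part of $\theta_v$ between the outgoing arc and the circle. The same commutation rule places $E$ between the two new fields, and the term is $-i(CE\Phi+\Phi EC)$.

Summing over $v$, we find that correlators are annihilated by the derivation
\begin{equation*}
\Phi\longmapsto E\mathsf L+\mathsf RE-i(CE\Phi+\Phi EC).
\end{equation*}
Expanding $\partial_r\Lambda-i[f,\Lambda]$, with $\partial_r\tau=\tau/\sin r$ and $[Z,E]=iE$, gives exactly this expression.
\end{proof}

\subsection{Transport from one pole to the other}

For $\rho<\pi$, let $M(r)$ solve $\partial_rM=i[f,M]$ with $M(\rho)=a^-\bar E/\tau(\rho)$. Then $m=\tau M$ is the series of iterated integrals defined by
\begin{equation}\label{eq:m}
m(r)=a^-\bar E-i\int_r^\rho\Bigl(\frac{\tau(r)}{\tau(r')}\Bigr)^{1-i\ad Z}[\Phi(r'),m(r')]\,dr'.
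\end{equation}
The exponent has real part $0$ on entries $(j^-,k^+)$, and real part $1$ or $2$ on the other entries. All kernels are thus bounded by $1$, and Lemma~\ref{lem:bounds} allows $\rho=\pi$ and $r=0$. For $\rho=\pi$ write $\langle m(0)\rangle=\mm(z)\bar E$.

\begin{cor}\label{cor:Ward}
For $\rho=\pi$ and $0<\varepsilon<\pi$,
\begin{equation}\label{eq:Ward}
i\bigl\langle\{\Lambda,M\}(\varepsilon)\bigr\rangle=1,\qquad
D\int_\varepsilon^\pi\langle\Str\Phi\rangle\,dr=\bigl\langle\Str(M\,D\Lambda)(\varepsilon)\bigr\rangle+2i\sum_ka_k^- .
\end{equation}
\end{cor}

\begin{proof}
First let $\rho<\pi$. The expression $\Xi=QM-i\{\Lambda,M\}+1$ satisfies
\begin{equation*}
\partial_r\Xi=i[f,\Xi],\qquad\Xi(\rho)=-i\{E\Phi^+(\rho)-\Phi^-(\rho)E,\ a^-\bar E\}/\tau(\rho).
\end{equation*}
Transport from $\rho$ to $r\ge\varepsilon$ multiplies kernels by at most $\tau(\rho)/\tau(\varepsilon)$. By \eqref{eq:bound}, correlators containing $\Xi$ are therefore $O(\sin\rho\,|\log\sin\rho|)$ as $\rho\to\pi$. So $\langle QM(\varepsilon)\rangle=0$ gives the first identity.

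Cyclicity of the supertrace gives
\begin{equation*}
Q\Str(M\,D\Phi)=\Str\bigl((\Xi-1)D\Phi\bigr)-\partial_r\Str(M\,D\Lambda).
\end{equation*}
Integrate from $\varepsilon$ to $\rho$ and apply Theorem~\ref{thm:gauge}. Since $\langle\Str(M\,D\Lambda)(\rho)\rangle\to-2i\sum a_k^-$, this is the second identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:constraint}]
Write $\Lambda/\tau=-2i(s+z)E+\Psi$. Lemma~\ref{lem:limit} computes the contribution of $\Psi$ to \eqref{eq:Ward} as $\varepsilon\to0$. The $(-,-)$ entry of the first identity becomes
\begin{equation}\label{eq:first}
2(s+z)\mm+i\hbar\Bigl(\frac{a^+\nabla\mm}{x'}-\sum_k\frac{a_k^+\mm_k}{x-x_k}\Bigr)=1,
\end{equation}
where $\mm_k=\mm(z_k)$. As $i\hbar=-4h$, this is the Tutte equation \eqref{eq:Tutte} for $4a^+\mm$, with $u=s^2$. Since $s^2-y$ is invertible, induction on the order in $h$ gives $4a^+\mm=H(s^2;z)$.

In the second identity, eliminate $\nabla\mm$ by \eqref{eq:first}. This gives
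\begin{equation*}
D\int_0^\pi\langle\Str\Phi\rangle\,dr=2i\sum_j\bigl(a_j^++a_j^--\mm_j-2(s+z_j)a_j^+\mm_j\bigr)-2\hbar\sum_{j,k}\frac{a_j^+a_k^+(\mm_j+\mm_k)}{x_j-x_k}.
\end{equation*}
The double sum vanishes by antisymmetry. Moreover $\mm+2(s+z)a^+\mm=sH(s^2;z)$, and $a^++a^-=s/(s^2-y)$ is the function $2\cosh(2\phi\sqrt y)$. Expanding $H$ in partial fractions, we obtain for $0<\phi<\pi$
\begin{equation*}
\phi\int_0^\pi\langle\Str\Phi(r,\phi)\rangle\,dr=2i\sum_k\Bigl(\Res_u\cosh(2\phi\sqrt u)H(u;z_k)\,du-\cosh(2\phi z_k)\Bigr).
\end{equation*}
As $\phi\to\pi$ we have $b\le\sin\phi\to0$, so the left-hand side tends to zero by \eqref{eq:bound}. The limit of the identity is \eqref{eq:constraint}.
\end{proof}

\appendix
\section{Two technical lemmas}

All statements concern one coefficient \eqref{eq:series} at one order in $\hbar$. Elements of the convolution algebra are paired with a smooth function of the total angle $t=\sum\phi_j$ which vanishes near $\pi$.

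\begin{lem}\label{lem:bounds}
Let $O$ be a product of fields integrated against a bounded function of their arcs. Then $\langle O\rangle$ converges absolutely, and
\begin{equation}\label{eq:bound}
|\langle\Phi(\xi)\,O\rangle|\le \mathrm{const}\cdot b\log(2/b).
\end{equation}
Moreover, the lower bound on the $b_j$ in the proof of Theorem~\ref{thm:gauge} can be removed.
\end{lem}

\begin{proof}
We have $\oint d\gamma/\sin\phi=O(\log(2/b))$. Integrating over the arcs of $O$ thus leaves a function bounded by a multiple of $\prod\log(2/b_j)$, to be integrated against $\mu^\flat$.

If a side joins distinct corners, its $b$ has law $2b\,db$. Otherwise $b=|\sin\frac\alpha2|\sin d$, where $\alpha$ is the angle of the boundary holonomy $R$ and $d$ is the distance from the corner to its axis. The density of $R$ is $O(1/|\sin\frac\alpha2|)$. Indeed $R$ is a Haar element, or a product of independent factors with such densities, and a product of two or more has bounded density. In all cases $b$ has density $O(b\log(2/b))$. Hence $\log b$ has all moments, $1/b\in L^{3/2}$, and $\langle O\rangle$ converges.

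For \eqref{eq:bound} we condition $\mu^\flat$ on the length $\ell$ of the side carrying $\Phi(\xi)/b$. There are three cases.
\begin{enumerate}
\item[(a)] The side joins distinct corners. Conditioning puts the second at distance $\ell$ from the first, in a uniform direction. After averaging over this direction, all moments of the $\log b_j$ are bounded uniformly in $\ell$.
\item[(b)] The side is a whole boundary circle, and its component has another one. Then $R$ is a free generator. Conditioning makes it the product of a uniform rotation about the corner and a translation by $\ell$ in a uniform direction. The moments are again uniformly bounded.
\item[(c)] The side is the whole boundary of its component. Then $R$ is conditioned as in (b), and the fibre over $R$ has mass $O(1/|\sin\frac\alpha2|)$. Its average over the rotation is $O(\log(2/b))$.
\end{enumerate}
This proves \eqref{eq:bound}.

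Finally, multiply the test function in Theorem~\ref{thm:gauge} by smooth cutoffs at $\phi_j=\eta$. Each term of $\langle QO\rangle$, including those from derivatives of the cutoffs, has at most one extra factor $O(1/\phi_j)$. It also has at most one constraint, of the form $r_j=\mathrm{const}$ or $r_j=r_{j'}$.

Solve the constraint for one $\gamma_j$, which gives a factor $O(1/|b_j\cos\phi_j|)$ including the extra factor. For $r_j=\mathrm{const}$ this lies in $L^{3/2}$. For $r_j=r_{j'}$, at most one of the two angles is close to $\pi/2$, and we solve for the other arc, preferring the one with the extra factor when it is small. The remaining arcs give logarithms. By H\"older's inequality we may let $\eta\to0$ under the integral.
\end{proof}

Let $\Lim$ be the limit as $L\to\infty$ of the mean over $\log\tau(\varepsilon)\in[-L,0]$. It annihilates $\tau(\varepsilon)^{i\zeta}$ for real $\zeta\neq0$.

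\begin{lem}\label{lem:limit}
Let $\Psi=(E\Phi^+-\Phi^-E)/\tau$, and let different lines have different labels. At $r=\varepsilon$,
\begin{align}
\Lim\,\langle\{\Psi,m\}\rangle_{--}&=\hbar\Bigl(\frac{a^+\nabla\mm}{x'}-\sum_k\frac{a_k^+\mm_k}{x-x_k}\Bigr),\label{eq:lim1}\\
\Lim\,\langle\Str(m\,D\Psi)\rangle&=-2\hbar\sum_j\Bigl(\frac{(a_j^+)^2(\nabla\mm)(z_j)}{x_j'}+\sum_k\frac{a_j^+a_k^+\mm_j}{x_j-x_k}\Bigr).\label{eq:lim2}
\end{align}
\end{lem}

\begin{proof}
Put $\hat\Phi^\pm=e^{\pm i\phi}\Phi/b$. Up to a factor $1+O(\varepsilon^2)$ we have $\Psi/2=E\hat\Phi^+-\hat\Phi^-E$. We compute with $\Psi/2$ and call its side the \emph{short side}. In \eqref{eq:lim2} we compute the diagonal entries with label $z$ and then take the supertrace. Write $\sigma=z+z_k$ and $\zeta=z-z_k$, and let
\begin{equation*}
S=\frac{\hbar e^{\sigma t}}{2\sinh\pi\sigma},\qquad\text{noting that}\qquad x-x_k=\frac{\sinh\pi\sigma\,\sinh\pi\zeta}{\pi}.
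\end{equation*}
A term is \emph{direct} if a line joins the two indices of the short side to each other without passing through the outer indices of $m$. Otherwise the index shared by $m$ and $\Psi$ lies on a closed line, with a label $z_k$, and we call it an \emph{exchange} term. We order the fields in \eqref{eq:m} by increasing radius.

\subsubsection*{Collapsing a triangle}
Suppose that the short side lies on a triangle, and that its component is not a once-punctured monogon. We may pass to the limit under the integral. In cases (a) and (b) above this follows from the uniform moment bounds.

In case (c) the term is direct and occurs in the combination $\hat\Phi^+_{--}-\hat\Phi^-_{++}$. The weight of the corner is then $2i\sin(\phi+\frac{\theta_v}2)e^{-z\theta_v}$. This is $O(|\sin\frac\alpha2|)$, because $R$ is within $O(b)$ of the rotation by $2\phi+\theta_v$ about the corner, and $b\le|\sin\frac\alpha2|$. It cancels the singular mass of the fibre. The fibre measures are continuous for $R\ne1$. Without punctures this holds because the product of commutators is a proper submersion there. With punctures, solve for one puncture holonomy and use H\"older's inequality.

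In the limit, almost surely, the other edges keep positive length and the triangle collapses to an edge $e$. Its circumcircle becomes the circle through the ends of $e$ tangent to the direction of the short side. So the bending of the short side tends to $\pi-\phi$ modulo $2\pi$, and the bending of $e$ is cut in two at a uniform point. Every triangulation with a marked end of an edge arises once. The loss of a triangle and two edges gives a factor $2\pi\hbar$. On a diagonal entry the result is
\begin{equation}\label{eq:collapse}
\Phi_{pp}/b\longrightarrow-\hbar\,G_{2Z_p}(\pi-\phi)\,\partial/\partial Z_p,
\end{equation}
where the derivative acts on the weights $e^{-\theta_vZ_p}$ along a new closed line.

\subsubsection*{Direct terms}
Suppose next that the short side lies on a digon. If its partner is neither first nor last in $m$, the partner has $\phi'\sim b/\sin r'$. By \eqref{eq:digon} it is replaced in the limit by $\hbar G_{Z_p+Z_q}(\pi-\phi)/\sin r'$. The integral over $r'$ is dominated by the logarithms of the first and last sides. On a diagonal entry this is \eqref{eq:collapse} again, now acting on the term $-Z/\sin r$ of $f$.

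The entries of $m(\varepsilon)$ not of type $(-,+)$ carry a factor bounded by $\tau(\varepsilon)/\tau(r_{\rm first})$. They contribute zero in the limit, unless the partner is the first field. A first partner always gives an exchange term. A last partner puts $\bar E$ on the line of the short side, so it does not occur in a direct term of type $(-,+)$.

Thus only $m_{-+}(\hat\Phi^+_{--}-\hat\Phi^-_{++})$ contributes direct terms. By \eqref{eq:G} and \eqref{eq:collapse} they add up, apart from the punctured monogon, to
\begin{equation}\label{eq:direct}
\frac{\hbar a^+}{2x'}\bigl(\partial+(\partial\mathcal F)\bigr)\mm .
\end{equation}
The term $\partial\mathcal F$ comes from case (c), by \eqref{eq:closed}.

\subsubsection*{The punctured monogon}
Let $\theta$ be the angle of the puncture, $d$ its distance from the corner, and $\beta$ the bending of the side. Then $b=|\sin\frac\theta2|\sin d$, and the corner has angle $2\beta+\theta$. Each of the two solutions $d$ contributes to $\Phi/b$ with the measure $\hbar\,d\theta/(4\sin^2\frac\theta2\,|\cos d|)$.

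As $\varepsilon\to0$, either $d\to0$ and $\beta\equiv\pi-\phi-\theta$, or $d\to\pi$ and $\beta\equiv\pi-\phi$. The sines in the weights of the corner and the puncture cancel the denominator. The contribution is $\mm$ times
\begin{equation}\label{eq:tadpole}
\hbar\int_0^\infty e^{-\sigma\theta}\bigl(G_{2z}(\pi-\phi)-G_{2z}(\pi-\phi-\theta)\bigr)d\theta=\frac{\hbar a^+}{2x'}\Bigl(\frac1\sigma+\frac1\zeta\Bigr)-\frac S\zeta .
\end{equation}

\subsubsection*{Exchange terms}
The entry of $m(\varepsilon)$ of type $(-,+)$ with labels $(z,z_k)$ is $\tau(\varepsilon)^{-i\zeta}$ times an iterated integral whose kernel does not depend on $\varepsilon$. We have just seen that the correlator of this integral with the short side converges, unless there is a first or last partner. So those terms have $\Lim$ zero.

For a first or last partner, the integral over $\log\tau(r')$ has a pure phase or a decaying exponential, times an amplitude of bounded variation away from $\phi'=\pi/2$. It is therefore bounded, and asymptotic to the sum of the contributions of its two ends. An end at another field gives a multiple of $\tau(\varepsilon)^{-i\zeta}$, and the end at $r'=\pi$ gives a multiple of $\tau(\varepsilon)^{-2i\zeta}$. Only the end $r'=O(\varepsilon)$ of a first partner survives.

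There, $w=\tau(\varepsilon)/\tau(r')$ tends to $\sin\phi'/\sin\phi\in(0,1)$, and the bending of the digon tends to $\pi-t$, where $t=\phi+\phi'$. At fixed $t$,
\begin{equation*}
\phi'=\arg(1+we^{it}),\qquad\frac{e^{\pm i\phi}\,d\phi'}{\sin\phi'}=\frac{dw}{w(w+e^{\mp it})}.
\end{equation*}
The rest of $m$ may be replaced by $\mm\bar E$. Contracting $\hat\Phi^\pm_{pq}$ with the field in $-i[\Phi,\mm\bar E]$ thus gives the kernel
\begin{equation*}
\hbar\,G_{Z_p+Z_q}(\pi-t)\int_0^1\frac{\chi\,w^{\lambda-1}\,dw}{w+e^{\mp it}}.
\end{equation*}
Here $\lambda$ is the exponent in \eqref{eq:m}, and $\chi=1$ for \eqref{eq:lim1} while $\chi=-2\phi$ for \eqref{eq:lim2}. For imaginary $\lambda$, the mean $\Lim$ amounts to the rule $\int_0^1w^{\lambda-1}dw=1/\lambda$. Including the sign of the closed line, we find
\begin{align*}
(mE\hat\Phi^+)_{--}:&\quad J_1=i\mm_k\Bigl[S\int_0^1\frac{\chi\,w^{-i\zeta}\,dw}{w(1+we^{it})}\Bigr],&
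-(m\hat\Phi^-E)_{--}:&\quad J_2=-i\mm\Bigl[S\int_0^1\frac{\chi\,w^{-i\zeta}\,dw}{w}\Bigr],\\
-(\hat\Phi^-Em)_{--}:&\quad J_3=i\mm_k\Bigl[S\int_0^1\frac{\chi\,w^{i\zeta}\,dw}{w+e^{it}}\Bigr],&
-(mE\hat\Phi^+)_{++}:&\quad J_4=i\mm_k\Bigl[S\int_0^1\frac{\chi\,w^{-i\zeta}\,dw}{w+e^{-it}}\Bigr].
\end{align*}
Products inside square brackets are pointwise in $t$. The term $J_2$ is the sum of the contributions of $k^+$ and $k^-$.

\subsubsection*{Proof of \eqref{eq:lim1}}
We need $J_1+J_2+J_3$ with $\chi=1$. The term $J_2=\mm S/\zeta$ cancels the last term of \eqref{eq:tadpole}. After the substitution $w\mapsto1/w$ in $J_3$,
\begin{equation*}
J_1+J_3=i\mm_k\Bigl[S\int_0^\infty\frac{w^{-i\zeta-1}\,dw}{1+we^{it}}\Bigr]=-\mm_k\Bigl[\frac{\pi Se^{-\zeta t}}{\sinh\pi\zeta}\Bigr]=-\frac{\hbar\,a_k^+\mm_k}{2(x-x_k)}.
\end{equation*}
Adding \eqref{eq:direct} and \eqref{eq:tadpole}, summing over $k$ and doubling gives \eqref{eq:lim1}.

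\subsubsection*{Proof of \eqref{eq:lim2}}
We need $J_1+J_2+J_4$ with $\chi=-2\phi$. This equals $i(\mm_k-\mm)\bigl[S\int_0^1\chi w^{-i\zeta}dw/w\bigr]$. Both labels are now summed, so we may interchange them in the term with $\mm_k$. The coefficient of $\mm$ becomes
\begin{equation*}
\Bigl[4S\int_0^1\phi\sin(\zeta\log w)\frac{dw}w\Bigr]=-\Bigl[\frac{2S}\zeta\Bigl(t+\frac{\pi\sinh\zeta t}{\sinh\pi\zeta}\Bigr)\Bigr].
\end{equation*}
To evaluate the integral we used
\begin{equation*}
\phi=t+\sum_{l\ge1}\frac{(-w)^l\sin lt}{l},\qquad\sum_{l\ge1}\frac{(-1)^{l-1}l\sin lt}{l^2+\zeta^2}=\frac{\pi\sinh\zeta t}{2\sinh\pi\zeta}.
\end{equation*}
The part $-[2tS/\zeta]$ cancels $D(-S/\zeta)$, which comes from \eqref{eq:tadpole}. Since $a^+a_k^+=(a^+-a_k^+)/2\zeta$, the other part is $-\hbar a^+a_k^+/(x-x_k)$. In \eqref{eq:direct} and in the rest of \eqref{eq:tadpole}, the operator $D$ replaces $a^+$ by $-2(a^+)^2$. Summing and doubling gives \eqref{eq:lim2}.
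\end{proof}

\begin{thebibliography}{99}
\bibitem{AMW02} A.~Alekseev, E.~Meinrenken, C.~Woodward, \emph{Duistermaat--Heckman measures and moduli spaces of flat bundles over surfaces}, Geom. Funct. Anal. 12 (2002).
\bibitem{AMN23} L.~Anagnostou, S.~Mullane, P.~Norbury, \emph{Weil--Petersson volumes, stability conditions and wall-crossing}, arXiv:2310.13281.
\bibitem{BCEG21} R.~Belliard, S.~Charbonnier, B.~Eynard, E.~Garcia-Failde, \emph{Topological recursion for generalised Kontsevich graphs and $r$-spin intersection numbers}, arXiv:2105.08035.
\bibitem{CEMR24} S.~Collier, L.~Eberhardt, B.~M\"uhlmann, V.~A.~Rodriguez, \emph{The complex Liouville string: the matrix integral}, arXiv:2410.07345.
\bibitem{DN09} N.~Do, P.~Norbury, \emph{Weil--Petersson volumes and cone surfaces}, Geom. Dedicata 141 (2009).
\bibitem{EMP23} A.~Eremenko, G.~Mondello, D.~Panov, \emph{Moduli of spherical tori with one conical point}, Geom. Topol. 27 (2023), 3619--3698.
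\bibitem{EO07} B.~Eynard, N.~Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).
\bibitem{EO07b} B.~Eynard, N.~Orantin, \emph{Weil--Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models}, arXiv:0705.3600.
\bibitem{GLN23} A.~Giacchetto, D.~Lewa\'nski, P.~Norbury, \emph{An intersection-theoretic proof of the Harer--Zagier formula}, Algebr. Geom. 10 (2023).
\bibitem{Gol84} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem{GJYZ26} S.~Guo, C.~Ji, C.~Yang, Q.~Zhang, \emph{Generalized Kontsevich model, topological recursion, and $r$-spin theory}, arXiv:2605.02643.
\bibitem{HZ86} J.~Harer, D.~Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).
\bibitem{KMMMZ92} S.~Kharchev, A.~Marshakov, A.~Mironov, A.~Morozov, A.~Zabrodin, \emph{Towards unified theory of 2d gravity}, Nuclear Phys. B 380 (1992).
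\bibitem{Kon92} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).
\bibitem{KP94} R.~Kulkarni, U.~Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. 216 (1994).
\bibitem{MS10} G.~Menon, R.~Srinivasan, \emph{Kinetic theory and Lax equations for shock clustering and Burgers turbulence}, J. Stat. Phys. 140 (2010).
\bibitem{Mir07} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
\bibitem{MP19} G.~Mondello, D.~Panov, \emph{Spherical surfaces with conical points: systole inequality and moduli spaces with many connected components}, Geom. Funct. Anal. 29 (2019).
\bibitem{Sau20} A.~Sauvaget, \emph{Volumes of moduli spaces of flat surfaces}, arXiv:2004.03198.
\bibitem{VS93} A.~Veselov, A.~Shabat, \emph{Dressing chains and the spectral theory of the Schr\"odinger operator}, Funct. Anal. Appl. 27 (1993).
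\bibitem{WP26} \emph{Weil--Petersson volumes for arbitrary cone angles}, arXiv:2612.48371.
\bibitem{Wit91} E.~Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).
\end{thebibliography}

\end{document}
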